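\documentclass{amsart}
\usepackage{amssymb}

\newcounter{lemma}
\newtheorem{Theorem}{Theorem}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem*{TheoremC}{Theorem C}
\newtheorem{Lemma}[lemma]{Lemma}
\newtheorem{Corollary}[lemma]{Corollary}
\newtheorem{Proposition}[lemma]{Proposition}

\def\HH{\mathbb H}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\cA{\mathcal A}
\def\cE{\mathcal E}
\def\cG{\mathcal G}
\def\cL{\mathcal L}
\def\cN{\mathcal N}
\def\cR{\mathcal R}
\def\cS{\mathcal S}
\def\hh{\hat h}
\newcommand{\pr}[1]{\langle #1\rangle}
\newcommand{\psum}{\sideset{}{'}\sum}

\begin{document}

\title{Cuspidal divisor classes and points of small degree on $X_1(p)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $\varepsilon>0$ and every sufficiently large
prime $p$, all points of $X_1(p)$ of degree at most
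$p^{3/5-\varepsilon}$ over $\Q$ are cusps. Equivalently, if an elliptic
curve over a number field of degree $d$ has a rational point of prime
order $p$, then $p\ll_\varepsilon d^{5/3+\varepsilon}$. The proof uses the
N\'eron--Tate height to measure how far the sum of the conjugates of a
point lies from the cuspidal divisor class group, and finds two
incompatible estimates for this distance.
\end{abstract}

\maketitle

\section{Introduction}

By the theorem of Manin and Drinfeld, every cuspidal divisor of degree
$0$ on $X_1(N)$ has a multiple that is the divisor of a modular unit.
The cusps therefore generate a finite subgroup of the Jacobian $J_1(N)$.
Yang \cite{Yang} found explicit bases for the units supported on the
$\infty$-cusps. He asked for the structure of the resulting class group,
and whether it accounts for all rational torsion. Yang and Yu \cite{YY}
determined its $p$-part at level $p^n$ for regular $p$. At prime level,
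Ohta \cite{Ohta} showed that it is the whole rational torsion subgroup up
to $2$-groups. Najman, Nie, Wei, Zhu and Zou \cite{NNWZZ} have now proved
that $J_1(N)(\Q)_{\rm tors}$ is cuspidal for every $N$.

The question behind this work concerns the curve itself. A point of
degree $d$ gives a rational divisor class, and one hopes that knowledge
of such classes forces the point to be a cusp. Mazur \cite{Mazur},
Kamienny \cite{Kamienny} and Merel \cite{Merel} carried this out for
$d=1$, for $d=2$ and for all $d$. Their method needs the point to reduce
to a cusp at every place above a small prime, so it gives bounds that are
at least exponential in $d$. Oesterl\'e's bound for the prime order of a
torsion point is $p\le(1+3^{d/2})^2$; see \cite{DKSS}. The recent new
proof of Merel's theorem in \cite{Yap} also goes through the formal
immersion criterion at the cusps.

Much more is expected. Clark, Cook and Stankewicz \cite{CCS} conjecture
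that the torsion subgroup has order $O(d\log\log d)$, and even a
polynomial bound is a well-known conjecture \cite{CP}. Polynomial bounds
are known for curves with integral $j$-invariant \cite{HS99}, with bounded
Szpiro ratio \cite{Petsche}, or geometrically isogenous to a curve over
$\Q$ \cite{BG}. According to \cite[\S1.4]{Turcas}, Alp\"oge has announced,
without proofs, a bound $O(d^4)$ in Serre's uniformity problem, which would
give $p\ll d^4$. We know of no published proof of a polynomial bound valid
for all curves. We prove the following.

\begin{Theorem}\label{main}
Let $\varepsilon>0$. If $p$ is a sufficiently large prime, every
non-cuspidal point of $X_1(p)$ has degree greater than
$p^{3/5-\varepsilon}$ over $\Q$. Consequently there is a constant
$C_\varepsilon$ such that
$$p\le C_\varepsilon\, d^{5/3+\varepsilon}$$
whenever an elliptic curve over a number field of degree $d$ has a
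rational point of prime order $p$.
\end{Theorem}

For $p\equiv1\bmod3$ there are CM points of degree $(p-1)/3$, so the best
possible exponent would be $1$. We do not reach it, and we treat only
points of prime order.

Let $D$ be the sum of the conjugates of a hypothetical point. By Kato's
theorem, the class of $D$ is supported on newforms whose central $L$-value
vanishes. We combine this with Mumford's inequality \cite{Mumford}, a sieve
in the Hecke algebra and a determinant of theta functions, and conclude
that the N\'eron--Tate height of $D$ is very small. We then construct a
modular form in two variables that vanishes to high order on the diagonal,
and use it to show that the height cannot be so small.

Heights and the winding quotient were combined earlier by Parent
\cite{Parent}, to bound the heights of quadratic points on $X_0(p)$. Our
two-variable form is modelled on Vojta's divisor \cite{Vojta}, and the
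theta determinant is an interpolation determinant in the sense of
Laurent. The diamond operators and Hecke correspondences take the place
of Roth's or Dyson's lemma.

Section \ref{sec:method} reduces Theorem \ref{main} to the two estimates.
Sections \ref{sec:point} and \ref{sec:heights} contain preliminaries on the
point and on heights. The estimates are proved in Sections \ref{sec:upper}
and \ref{sec:lower}.

\section{Methodology}\label{sec:method}

\subsection{Notations and conventions}
Fix $0<\varepsilon\le1/20$ and put $\xi=\varepsilon/10$. Implied constants
depend at most on $\varepsilon$, the prime $p$ is large, and $o(1)$ refers
to $p\to\infty$. The letter $\ell$ denotes a prime. We suppose that
$(E,P)$ is a non-cuspidal point of $X_1(p)$ whose residue field $K$ has degree
$$d\le p^{3/5-\varepsilon},$$
and seek a contradiction. The pair is chosen within its isogeny class as
in Lemma \ref{conj}.

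Put $N=23p$. Let $X'/\Q$ be the modular curve classifying $(E,\pm P,C)$,
where $C$ is a subgroup of order $23$. The curve $X_0(23)$ has genus $2$
and no elliptic points, so $X'\to X_0(23)$ is unramified outside the cusps.
The group $G=(\Z/p\Z)^\times/\pm1$ acts by $\pr c(E,P,C)=(E,cP,C)$. Choose
$C$, and let $H\subset G$ be the stabilizer of the Galois orbit of
$(E,P,C)$. We let
\begin{align*}
X&=X'/H=\Gamma\backslash\HH^*,\text{ with Jacobian $J$ and genus $g$},\\
D&=\text{the image of the orbit in $X$, as a reduced divisor},\\
\delta&=\deg D,\qquad t=(G:H),\qquad I=\deg(j:X\to\mathbb P^1).
\end{align*}
The $t$ translates $\pr cD$ are disjoint, $D$ injects into $X_0(N)$, and
\begin{equation}\label{sizes}
I=24(p+1)t\asymp p^2/|H|,\qquad \delta\asymp d/|H|,\qquad 2g-2<I/6 .
\end{equation}
In particular $|H|\ll d$.

A point $x\in X(\overline\Q)$ has a class in $J(\overline\Q)\otimes\R$,
namely that of $x$ minus any cusp. We extend this linearly to divisors.
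Cusps, and hence divisors of modular forms, have class $0$. We write
$\pr{\ ,\ }$ for the N\'eron--Tate pairing, normalized as minus the
arithmetic intersection pairing, and $\|\ \|$ for its norm. Let $h(x)$ be the
absolute logarithmic Weil height of $j(x)$, with $h(x)=0$ at cusps. For
$x\in D$ we put
$$h=h(x),\qquad \hh=\|x\|^2 .$$
By Galois invariance these do not depend on $x$, and $\pr{D,x}=\|D\|^2/\delta$.

The correspondence $T_n$ sums the quotients by subgroups of order $n$ that
meet $\pr P$ and $C$ trivially. We have $\|T_n\|\le\sigma(n)$ and
\begin{equation}\label{hecke}
T_nT_{n'}=\sum_{e\mid(n,n'),\ (e,N)=1}e\pr eT_{nn'/e^2}.
\end{equation}
If $(n,N)=1$, the adjoint of $T_n$ is $\pr n^{-1}T_n$.

\subsection{Quoted results}

\begin{TheoremA}[Kato {\cite[Corollary 14.3]{Kato}}]
If $f$ is a newform of weight $2$ with $L(f,1)\ne0$, then the associated
abelian variety $A_f$ has finitely many rational points.
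\end{TheoremA}

\begin{TheoremB}[Khuri-Makdisi \cite{KhM}]
For $N\ge3$, every modular form of weight at least $2$ on $\Gamma(N)$ is a
polynomial in Eisenstein series of weight $1$.
\end{TheoremB}

\begin{TheoremC}[\cite{Fujita}, \cite{Sakai}]
Consider a smooth projective complex surface with canonical class $\mathcal K$.
\begin{enumerate}
\item (Zariski decomposition) For a pseudo-effective divisor $L$ there is a
smallest effective $\Q$-divisor $\cN$ such that $L-\cN$ is nef. It is called
the negative part of $L$. Its components have negative self-intersection.
\item (Kawamata--Viehweg vanishing) For every nef and big $\Q$-divisor $M$,
we have $H^1(\mathcal K+\lceil M\rceil)=0$. On a surface no normal crossings
hypothesis is needed.
\end{enumerate}
\end{TheoremC}

\subsection{Reduction to two estimates}
Put
$$U=p^{3/5},\qquad Y=\begin{cases}p^{1/5},&\text{if }|H|\le p^{1/5-\xi},\\
p^{3/10},&\text{otherwise}.\end{cases}$$

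\begin{Proposition}\label{upper}
We have $\|D\|^2\le p^{5\xi}\bigl(pY\delta^2h/I+\delta|H|\hh/U\bigr)$.
\end{Proposition}

\begin{Proposition}\label{lower}
We have $\hh\ge h/15>0$ and
$$\hh\le p^{o(1)}\Bigl(1+\frac{d^2}{p|H|}\Bigr)
\Bigl(\frac{\|D\|^2}\delta+\Bigl(\frac{|H|}p\Bigr)^{1/4}h\Bigr).$$
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{main}]
The two propositions and \eqref{sizes} give
$$1\le p^{5\xi+o(1)}\Bigl(1+\frac{d^2}{p|H|}\Bigr)
\Bigl(\frac{Yd}p+\frac{|H|}{p^{3/5}}+\Bigl(\frac{|H|}p\Bigr)^{1/4}\Bigr).$$
The three terms in the last bracket are $O(p^{-1/10})$, $O(p^{-\varepsilon})$
and $O(p^{-1/10})$. Since $Y\le p^{1/5}|H|$, their products with
$d^2/(p|H|)$ are at most $d^3p^{-9/5}$, $d^2p^{-8/5}$ and $d^2p^{-5/4}$.
Each of these is at most $p^{-\varepsilon}$. Hence
$1\le p^{-\varepsilon/2+o(1)}$, which is false for large $p$.
\end{proof}

\section{Properties of the point}\label{sec:point}

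The first lemma follows the method of Hindry and Silverman \cite{HS99};
compare David \cite{David}.

\begin{Lemma}\label{large}
The invariant $j(E)$ is not integral, so $E$ has no complex multiplication.
Moreover $h\gg p^2/d\ge p^{7/5}$.
\end{Lemma}

\begin{proof}
For a place $v$ of $K$, let $n_v$ be the local degree, $\lambda_v$ the
N\'eron function, and $j_v=\log^+|j(E)|_v$. Thus $\sum n_vj_v=dh$, and
$\sum n_v\lambda_v$ vanishes at nonzero torsion points. We use the
following standard facts \cite{HS99,Petsche}.
\begin{itemize}
\item For $v$ finite, $\lambda_v\ge\frac12B_2(t_v)j_v$. Here $B_2$ is the
periodic Bernoulli function and $t_v:E(K)\to\R/\Z$ is the homomorphism
$v(u)/v(q)$ of the Tate parametrization, or $0$ if $j_v=0$.
\item For $v$ infinite and $\tau$ in the standard fundamental domain,
$\lambda_v(r_1+r_2\tau)\gg\max(1,j_v)$ when $|r_1|,|r_2|\le1/24$.
\item For any set of $s$ points,
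$\sum_{Q\ne Q'}\lambda_v(Q-Q')\ge-sj_v/12-O(s\log 2s)$. The last term is
absent for finite $v$.
\end{itemize}
Fix a place $w$. By pigeonholing, choose $s\ge p/576$ multiples of $P$
whose differences have $|t_w|\le1/24$, or $|r_1|,|r_2|\le1/24$ if $w$ is
infinite. Summing over all pairs and places gives
$pn_wj_w\ll dh+d\log p$. An infinite $w$ also gives $p\ll dh+d\log p$, so
$h\ge\log p$. Therefore
\begin{equation}\label{oneplace}
n_wj_w\ll dh/p\quad\text{for all }w.
\end{equation}
Suppose that $t_v(P)=0$ for all finite $v$. Using all $p$ multiples of $P$
we get $\sum_{v\nmid\infty}n_vj_v\ll dh/p$. With \eqref{oneplace} at the
infinite places this gives $dh\ll d^2h/p$, which is false. So $t_w(P)$ has
order $p$ for some finite $w$. The Tate parametrization is defined over an
extension of degree at most $2$, so $p$ divides
$\operatorname{ord}_wj(E)<0$. Thus $n_wj_w\ge p\log2$, and
\eqref{oneplace} finishes the proof.
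\end{proof}

For $x,y\in D$, let $\nu(x,y)$ be the degree of the cyclic isogeny between
the underlying curves, or $\infty$ if they are not isogenous. Every isogeny
between them is an integer multiple of the cyclic one. The next lemma uses
Elkies' argument with trees \cite{Elkies}.

\begin{Lemma}\label{conj}
After replacing $(E,P)$ by an isogenous pair, without increasing $d$, the
following holds. There is a set $\cS$ of at most $d$ squarefree integers,
forming a group modulo squares, that contains the prime-to-$p$ part of
every finite $\nu(x,y)$. For each $y\in D$, each element of $\cS$ arises
from at most $96$ points $x\in D$.
\end{Lemma}

\begin{proof}
Let $\cG\subset G_\Q$ be the stabilizer of the $\overline\Q$-isogeny class
of $E$. It acts, with finite orbits, on the tree of homothety classes of
lattices in $V_\ell E$, through $PGL_2(\Q_\ell)$. For $\ell\ne p$, the
centre of the orbit of the vertex of $E$ is a vertex or the midpoint of an
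edge. Move $E$ to that vertex, or to the nearer end of that edge. This is a
$K$-rational isogeny of degree prime to $p$. Afterwards each such orbit is
one vertex or two adjacent vertices. Sending $\sigma\in\cG$ to the product
of the primes $\ell\ne p$ at which it moves the vertex is a homomorphism to
$\Q^\times/\Q^{\times2}$, trivial on $G_K$. Let $\cS$ be its image.

Let $\mathbf e$ be the oriented edge from $E$ to $E/\pr P$ in the tree at $p$. We
claim that $|\cG\mathbf e|\le4$. Put $s=(\cG:G_K)$, and let $\chi$ be the mod $p$
cyclotomic character. Choose $\sigma\in\cG$ such that $\chi(\sigma)$ has
order at least $(p-1)s/d>2s$. For $\rho\in\cG$, some power $\sigma^i$ with
$1\le i\le s$ lies in $\rho G_K\rho^{-1}$. It acts on $(\rho E)[p]$ with
eigenvalues $1$ and $\chi(\sigma)^i\ne\pm1$. So its centralizer in
$PGL_2(\Q_p)$ is a split torus, and its fixed set is the apartment of that
torus. The torus is also the centralizer of $\sigma$, so it does not depend
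on $\rho$. Thus all the edges $\rho\mathbf e$ lie on one line. They are equidistant
from the centre of the orbit, which proves the claim.

The element of $\cS$ and the edge $\rho\mathbf e$ determine
$(\rho E,\pr{\rho P})$. There are $24$ subgroups of order $23$, and $D$
injects into $X_0(N)$. This gives the bound $96$.
\end{proof}

Let $S$ be the product of the primes up to $(\xi/10)\log p$. Then
$23\mid S$ and $S^2\le p^{\xi/2}$. Put
$$\cE=\{p^isu^2:\ i\ge0,\ s\in\cS,\ u\ge1\},\qquad
D_y=\{x\in D:\ \nu(x,y)\le I^2\}.$$

\begin{Lemma}\label{sparse}
\begin{enumerate}
\item The multiplicity of $D$ in $\pr cT_nD$ is at most $96$, and is $0$
unless $n\in\cE$.
\item We have $|D_y|\le p^{o(1)}$, and
$|\cE\cap[1,R]|\le p^{o(1)}R^{1/2}$ for $R\le p^5$.
\item We have $\sum_{n\in\cE,\ n>1,\ (n,S)=1}2^{\omega(n)}/n=o(1)$.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $x$ occurs in $\pr cT_ny$, then $n=\nu(x,y)u^2$ and the kernel is
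determined. So (1) follows from Lemma \ref{conj}.

There are $r\le\log_2d$ primes $\ell_i$ such that $s\in\cS$ is determined by
its gcd with $\prod\ell_i$. So if $f$ is multiplicative with
$0\le f(\ell)\le1$, then $\sum_{s\in\cS}f(s)\le\prod_i(1+f(\ell_i))$. For
$f(s)=s^{-\alpha}$, with any fixed $\alpha>0$, the product is $p^{o(1)}$.
Hence $|\cS\cap[1,p^5]|\le p^{o(1)}$, which gives (2).

For (3), take $f(\ell)=2/\ell$ for $\ell\nmid S$ and $f(\ell)=0$ otherwise.
Split $\sum f(\ell_i)$ at $\log p\log\log p$. Mertens' theorem and the bound
on $r$ show that both parts are $o(1)$. So the sum over $s$ is $1+o(1)$, as
are the corresponding sums over $u$ and $i$.
\end{proof}

\section{Heights on $X$}\label{sec:heights}

\subsection{Mumford's inequality}

\begin{Lemma}\label{mumford}
There is an absolute constant $c_0$ such that, for distinct
$x,z\in X(\overline\Q)$,
$$\pr{x,z}\le M(x,z):=\frac{1.1\,(h(x)+h(z))+c_0\,p\log p}I .$$
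\end{Lemma}

\begin{proof}
We may assume that neither point is a cusp, and work over a sufficiently
large number field. At a finite place $v$, put on the Berkovich $j$-line
the Dirac measure at the Gauss point. At an infinite place use the
hyperbolic probability measure. The Green function of this measure is
$$-\log|j-j'|_v+\rho_v(j)+\rho_v(j').$$
Here $\rho_v=\log^+|\cdot|_v$ for finite $v$. For infinite $v$,
$\rho_v(j(\tau))$ is $-\log(|\eta(\tau)|^{24}(\operatorname{Im}\tau)^6)$ plus
a constant. The normalized sum $h_*$ of the $\rho_v$ satisfies
$h_*(x)\le h(x)+O(1)$.

Let $g_v$ be the symmetric Green function on $X$, of mean zero, for the
pulled back measure divided by $I$ (see \cite{Zhang} for finite $v$). Let
$(x,z)$ be the normalized sum of the $g_v(x,z)$. On disjoint divisors of
degree $0$, this is N\'eron's decomposition of $-\pr{\ ,\ }$. Therefore
$$(x,z)+\pr{x,z}=a(x)+a(z)$$
for some function $a$. Sum over $z$ in a fibre of $j$. The fibre has class
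$0$, and the Green functions add up to that of the $j$-line. So the left
side becomes $h_*(x)+h_*(z)$, and it follows that $a=h_*/I$. It remains
to bound $g_v$ from below.

For finite $v\nmid N$, the curve has good reduction and $g_v\ge0$.

Let $v$ divide $\ell\in\{23,p\}$. The measure is supported on two vertices
of the reduction graph \cite[Chapter 13]{KM}. On $X_0(N)$ their images are
joined by at least $p$ edges, one for each supersingular point, of length at
most $3\log\ell$. These lift to disjoint paths that are no longer. So the
resistance between the two vertices is at most $3(\log\ell)/p$. The Green
function of the Dirac measure at one of the two vertices is nonnegative,
and $g_v$ differs from it by at most twice this resistance. Hence
$g_v\ge-6(\log\ell)/p\ge-O(p\log p)/I$.

Let $v$ be infinite. Then $g_v=2\pi\int_0^\infty(k_s(x,z)-1/V)\,ds$, where
$k_s>0$ is the heat kernel of $\Gamma\backslash\HH$ and $V=\pi I/3$. Put
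$y_x=1+\log^+|j(x)|_v$. Comparison with $SL(2,\Z)$ gives $k_1(x,x)\ll y_x$.
Selberg's bound $\lambda_1\ge3/16$ \cite{Selberg} then gives
$$|k_s(x,z)-1/V|\ll e^{-3s/16}(y_xy_z)^{1/2}\qquad(s\ge1).$$
Use this for $s\ge6\log(Vy_xy_z)$, and positivity for smaller $s$. We get
$g_v\ge-O(\log(Vy_xy_z))/I$. Since $\log y=o(y)$, the lemma follows.
\end{proof}

For $x\ne z$ we put
$$\kappa(x,z)=M(x,z)-\pr{x,z}\ge0 .$$

\begin{Corollary}\label{self}
We have $\hh\ge h/15$.
\end{Corollary}

\begin{proof}
Let $\pi:X\to X_0(23)$ and $x\in D$. On the fixed curve $X_0(23)$, the function
$\|\cdot\|^2$ is a Weil height for a divisor of degree $4$, and $j$ has degree
$24$. So $\pr{x,\pi^*\pi x}=\|\pi x\|^2=(1/6+o(1))h$. The divisor
$\pi^*\pi x$ consists of $x$ and $I/24-1$ other points of height $h$. By
Lemmas \ref{large} and \ref{mumford}, $\hh\ge(1/6-2.2/24+o(1))h$.
\end{proof}

\subsection{Divisors of modular forms}
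Let $F(\tau,\tau')$ be a modular form of weight $12k$ in each variable, on
$\Gamma$ in $\tau$ and on some congruence subgroup in $\tau'$. We say that
$F$ has \emph{size at most $B$} if two conditions hold. First, the
expansions of all its $SL(2,\Z)^2$-translates have algebraic integer
coefficients. Second, all Galois conjugates of these expansions are bounded
by $e^B$ when $\tau,\tau'$ lie in the standard fundamental domain.

\begin{Lemma}\label{divisor}
Suppose that $F$ has size at most $B$, that $j(\tau')$ is algebraic of
height $h$, and that $F(\cdot,\tau')\ne0$. Let $Z$ be the divisor of
$F(\cdot,\tau')$ on $X$. Then for $x\in D$,
$$\sum_{z\in Z}M(x,z)\ll kh+B .$$
\end{Lemma}

\begin{proof}
Put $\varphi=F/(\eta(\tau)\eta(\tau'))^{24k}$. The $i$th elementary symmetric
function of the translates of $\varphi$ is a polynomial in $j,j'$, of degree
at most $ki$ in each, with algebraic integer coefficients. The Galois
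conjugates of these polynomials are the symmetric functions of the conjugate
expansions. So for every place $v$ and every point $z$ with $|j(z)|_v\le1$,
$$\log|\varphi(z,\tau')|_v\le k\log^+|j(\tau')|_v+
\begin{cases}0,&v\nmid\infty,\\ B+O(k),&v\mid\infty.\end{cases}$$
The norm of $\varphi(\cdot,\tau')$ to the $j$-line is a polynomial whose roots
are the finite values $j(z)$, $z\in Z$. Bounding its local Mahler measures gives
$\sum_{z\in Z}h(z)\le I(kh+B+O(k))$. Finally, $\deg Z=kI$ and $p\log p\ll h$.
\end{proof}

\subsection{A determinant of theta functions}

\begin{Lemma}\label{det}
Let $x,y\in D$ with $\nu(x,y)>p$, and let $R\le p^{4/5}$ be a positive
integer. Then
$$\sum_{n\le R}\ \sum_{z\in T_ny}\kappa(x,z)\ll|H|\,h\sqrt{R/p}.$$
\end{Lemma}

\begin{proof}
Let $a$ be the largest even integer with $2a^2R<p$, and put $b=aR$. The functions
$$\theta^a_\alpha(\tau,w)=\sum_{m\equiv\alpha\bmod a}e^{\pi im^2\tau/a+2\pi imw},
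\qquad\alpha\in\Z/a\Z,$$
are a basis of sections of a line bundle of degree $a$ on
$E_\tau=\C/(\Z+\tau\Z)$. For a set $\Sigma$ of $ab$ residues modulo $p$, put
$$F_\Sigma(\tau,\tau')=\det\bigl(\theta^a_\alpha(\tau,u/p)\,
\theta^b_\beta(\tau',u/p)\bigr)_{u\in\Sigma,\ (\alpha,\beta)}.$$
The theta vectors transform by Weil representations, which have finite image.
Up to a root of unity, a translate of $F_\Sigma$ is therefore the same
determinant formed with the series
$e^{\pi iar^2\tau}\theta^a_\alpha(\tau,r\tau+s)$, where
$(r,s)=(0,u/p)\gamma$, and similarly in $\tau'$. Such a series is a sum of
roots of unity times $q^{(m+ar)^2/2a}$, and the sum of the absolute values of
its terms is $O(1)$ on the fundamental domain. So for a suitable multiple $e$
of $24$, each $F_\Sigma^e$ is a form of weight $eab/2$ on $\Gamma_1(p)^2$, of
size $O(ep\log p)$.

\emph{Non-vanishing.} Suppose that every $F_\Sigma$ vanishes at $(\tau,\tau')$.
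Then the group $\Omega$ generated by $(1/p,1/p)$ lies on an effective divisor
$W\subset E_\tau\times E_{\tau'}$ of type $(a,b)$, with $W^2=2ab<p$. The divisor
$W$ has at most $a+b<p$ components. If a component $W_0$ is not
$\Omega$-stable, some $\Omega$-translate of $W$ does not contain it, and so
$|W_0\cap\Omega|\le W_0\cdot W$. As $W^2<p$, there is an $\Omega$-stable
component $W_0$ containing $\Omega$. It descends to the quotient by $\Omega$,
so $p$ divides $W_0^2\le W^2$. Hence $W_0^2=0$ and $W_0$ is an elliptic
subgroup. Both of its projections are nonconstant, so $E_\tau$ and
$E_{\tau'}$ are linked by an isogeny of degree at most $ab<p$.

Lift $x,y$ to $X'$, and let $\tilde x,\tilde y$ be the images of the lifts in
$X_1(p)$. By the above, there is a combination $F_0$ of at most $|H|$ of the
$F_\Sigma^e$, with integer coefficients in $[0,|H|]$, that is nonzero at
$(\pr c\tilde x,\tilde y)$ for all $c\in H$.

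\emph{Vanishing.} Suppose that $\phi:E_{\tau'}\to E_{\tau_0}$ has degree
$n\le R$ and $\phi(1/p)=1/p$. Its graph contains $\Omega$ and has
self-intersection $0$. The bundle of type $(a,b)$ has degree $an+b\le2b$ on
it. So the sections vanishing to order $i_0=\lfloor a/4\rfloor$ along the
graph form a space of dimension at least $ab-2bi_0\ge ab/2$. Extend such a
section to $\tau$ near $\tau_0$, keeping its coordinates in the theta basis
constant. By the heat equation $4\pi ia\,\partial_\tau=\partial_w^2$, its values
at the points $(u/p,u/p)$ vanish at $\tau_0$ to order at least $i_0/2$. Hence
each $F_\Sigma(\cdot,\tau')$ vanishes at $\tau_0$ to order at least
$abi_0/4\gg p\sqrt{p/R}$.

\emph{Conclusion.} Let $F$ be the product of the $H$-translates of $F_0$ in the
first variable, and let $Z$ be the divisor of $F(\cdot,\tilde y)$ on $X$. Then
$x\notin Z$. Different occurrences of a point in $\sum_{n\le R}T_ny$ come from
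multiples $u\phi_0$ of one isogeny with different $u\in[1,p/2)$. They therefore
give zeros of different factors of $F$. Thus
$$Z\ge c_1ep\sqrt{p/R}\,\sum_{n\le R}T_ny$$
with an absolute constant $c_1>0$. As $Z$ has class $0$, Lemma \ref{divisor} gives
$$\sum_{z\in Z}\kappa(x,z)=\sum_{z\in Z}M(x,z)\ll ep|H|h .$$
All terms on the left are nonnegative, so the lemma follows.
\end{proof}

\section{The upper bound}\label{sec:upper}

Put $Q=p^{1+\xi}$ and $w(n)=e^{-n/Q}$. A primed sum runs over positive
integers prime to $S$. Define
$$A=\psum_nw(n)T_n,\qquad B=\psum_n\frac{w(n)}nT_n .$$

\begin{Lemma}\label{operators}
We have $\|A\|\le p^{-10}$ on $J(\overline\Q)\otimes\R$, and
$\|B\|\le p^{-10}$ on $J(\Q)\otimes\R$.
\end{Lemma}

\begin{proof}
After complexifying, both spaces are orthogonal sums of Hecke-stable isotypic
parts, indexed by newforms $f$ of level $N_f\mid N$. For unit vectors $u,v$ in
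the $f$-part, the duality between cusp forms and the Hecke algebra shows that
$\sum\pr{T_nu,v}q^n$ is a combination of the $f(e\tau)$ with $e\mid N/N_f$. The
coefficients are $p^{O(1)}$, since $\|T_n\|\le\sigma(n)$. So
$F=\sum'\pr{T_nu,v}q^n$ is a combination of forms $f(e\tau)$ with
$eN_f\le NS^2$, again with coefficients $p^{O(1)}$.

The functional equation gives $|f(iy)|\ll y^{-2}e^{-2\pi/(N_fy)}$ for
$y\le1/N_f$. Hence $|F(iy)|\le p^{-11}$ for $0<y\le y_0=1/(2\pi Q)$. Now
$$\pr{Au,v}=F(iy_0),\qquad\pr{Bu,v}=2\pi\int_{y_0}^\infty F(iy)\,dy .$$
If $f$ occurs in $J(\Q)\otimes\C$, then $L(f,1)=0$ by Theorem A. In that case
$\int_0^\infty F(iy)\,dy=0$, and the second bound follows as well.
\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
Write $\beta=\|D\|^2$ and $\Lambda=\delta^2h/I$. Suppose that
\begin{equation}\label{suppose}
\beta>p^{5\xi}\bigl(pY\Lambda+\delta|H|\hh/U\bigr).
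\end{equation}
Let $\kappa_{n,c}\ge0$ be the sum of $\kappa(x,z)$ over $x\in D$ and over the
points $z$ of $\pr cT_nD$ that lie outside $D$. Put $\kappa_n=\kappa_{n,1}$.
For these points $h(z)\ll h+\log n$, by Faltings' isogeny inequality. So Lemma
\ref{sparse}(1) gives
\begin{equation}\label{basic}
0\le\pr{D,\pr cT_nD}+\kappa_{n,c}\le
96\,\beta\,\mathbf 1_\cE(n)+O\bigl(\Lambda\sigma(n)\log3n\bigr).
\end{equation}

\emph{Step 1: large $n$.} Let $x,y\in D$. If $x\in T_ny$, then
$n=\nu(x,y)u^2$, and the image of $u$ in $G$ lies in a fixed coset of $H$.
So $|\pr{x,Ay}|\le p^{-10}\hh$ implies
$$\psum_nw(n)\sum_{z\in T_ny,\ z\ne x}\kappa(x,z)
\ll p^{3\xi}|H|h+\bigl(|H|\,w(\nu(x,y))+p^{-10}\bigr)\hh .$$
For the $\delta p^{o(1)}$ pairs with $x\in D_y$, we use this for all $n>U$. For
the other pairs $w(\nu(x,y))$ is negligible. For them we use it when
$n>p^{4/5}$, and apply Lemma \ref{det} dyadically when $U<n\le p^{4/5}$. Since
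$(pU)^{-1/2}=p^{-4/5}$ and $\delta^2|H|h\asymp p^2\Lambda$, we obtain
\begin{equation}\label{step1}
\psum_{n>U}\frac{w(n)}n\kappa_n\ll
p^{6/5+3\xi}\Lambda+p^{4\xi}\delta|H|\hh/U=o(\beta).
\end{equation}

\emph{Step 2: $n$ with a small prime factor.} Let $\ell\le Y$ and $\ell\nmid S$.
By \eqref{hecke},
$$\frac{(T_\ell-\pr\ell)B}\ell+\frac{\pr\ell A}Q
=\psum_k\frac{w(k)}{\ell k}T_{\ell k}+\psum_kc_k\pr\ell T_k,$$
where
$$c_k=\frac{w(k)}Q-\frac{w(k)-w(\ell k)}{\ell k}\in\Bigl[0,\frac{w(k)}Q\Bigr].$$
This operator has nonnegative coefficients, and its norm on $J(\Q)\otimes\R$ is
$O(p^{-10})$. Apply the upper bound in \eqref{basic} to each term, and sum over
$\ell$. By Lemma \ref{sparse} and \eqref{suppose},
\begin{equation}\label{step2}
\sum_{\substack{\ell\le Y\\\ell\nmid S}}\psum_k\frac{w(k)}{\ell k}\kappa_{\ell k}
\ll\beta\psum_{n\in\cE}\frac{\omega(n)}n+\frac{\beta Yp^{o(1)}}{Q^{1/2}}
+YQ\Lambda p^{o(1)}=o(\beta).
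\end{equation}

\emph{Step 3: the remaining $n$.} Let $\cR$ be the set of integers $1<n\le U$
whose prime factors all exceed $Y$, and put $W=\sum_{n\in\cR}w(n)T_n/n$. Expand
$\pr{D,BD}=o(\beta)$. The lower bound in \eqref{basic}, with \eqref{step1} and
\eqref{step2}, gives
$$\pr{D,WD}\le-(1-o(1))\beta .$$
The same holds for $V=(W+W^*)/2$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{step3}
(1-o(1))\beta\le\|VD\|^2=\tfrac12\pr{D,W^*WD}+\tfrac12\pr{D,W^2D}.
\end{equation}
Expand the right side by \eqref{hecke}. If $nn'/e^2>1$, then $nn'/e^2>Y$. By
\eqref{basic} and Lemma \ref{sparse}(2), such terms contribute at most
$p^{o(1)}(\beta Y^{-1/2}+U^2\Lambda)=o(\beta)$. The other terms have $n=n'=e$.
Now $\pr{D,\pr nD}$ equals $\beta$ if $n\in H$, and is at most $O(\Lambda)$
otherwise. Hence
$$\|VD\|^2\le\frac\beta2\Bigl(\sum_{n\in\cR}\frac1n+
\sum_{n\in\cR,\ n\in H}\frac1n+o(1)\Bigr).$$
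If $Y=p^{3/10}$, then $\cR$ is the set of primes in $(Y,Y^2]$, and the bracket is
at most $2\log2+o(1)$. If $Y=p^{1/5}$, each $n\in\cR$ is a prime in $(Y,Y^3]$ or
a product of two primes in $(Y,Y^2]$. The second sum is then at most
$2|H|/Y=o(1)$, and the bracket is at most $\log3+\frac12(\log2)^2+o(1)$. In both
cases $\|VD\|^2\le0.7\beta$, contradicting \eqref{step3}.
\end{proof}

\section{The lower bound}\label{sec:lower}

Let $\cL=j^*\mathcal O(1)$, so that the sections of $\cL^k$ are the modular forms
of weight $12k$. On $X\times X$, let $\cA$ be the class of $\cL\boxtimes\cL$ and
let $\Delta$ be the diagonal. For an irreducible curve $Z\subset X\times X$, let
$e_1(Z),e_2(Z)$ be the degrees of its two projections. We call $Z$
\emph{special} if it lies over a modular curve $\Phi_\nu(j,j')=0$. In that case
$\nu\le Ie_2(Z)$. Throughout this section $m$ is an integer with
\begin{equation}\label{range}
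1\le m\le p^{-1/5}\sqrt I .
\end{equation}

\subsection{The negative part}

\begin{Lemma}\label{negative}
The divisor $\cA-m\Delta$ is pseudo-effective. Its negative part
$\cN=\sum\alpha_ZZ$ satisfies
$$\sum_{Z\text{ not special},\ \alpha_Z\ge1}\alpha_Z\,e_2(Z)
\ll\frac{m^3\log^2p}{\sqrt I}.$$
\end{Lemma}

\begin{proof}
Choose a rational number $s\in[I^{-1/2},2I^{-1/2}]$. By \eqref{sizes},
$s\cA-\Delta$ has positive square and positive degree, so it is big. Take an
effective $\Q$-divisor $\Xi\equiv s\cA$ with $\Xi\ge\Delta$.

Put $R=\sqrt I/(5m)$, and let $\ell\in[R,2R]$ with $\ell\nmid N$. Let
$\pi_1,\pi_2$ be the two projections of the correspondence $T_\ell\times T_\ell$.
They are \'etale away from the cusps. The divisor $\Xi_\ell=\pi_{1*}\pi_2^*\Xi$ is
numerically $s(\ell+1)^2\cA$ and contains $(\ell+1)\Delta$. As
$ms(\ell+1)\le1$, the class $\cA-m\Delta$ is the sum of the effective divisor
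$m(\Xi_\ell/(\ell+1)-\Delta)$ and a nef class. So it is pseudo-effective, and
\begin{equation}\label{dominate}
\cN\le(m/R)\,\Xi_\ell .
\end{equation}
Intersecting the nef class $\cA-m\Delta-\cN$ with fibres gives
\begin{equation}\label{fibre}
\sum_Z\alpha_Ze_i(Z)\le I-m\qquad(i=1,2).
\end{equation}
We show that different primes $\ell$ use essentially different parts of $\Xi$ in
\eqref{dominate}.

Let $Z$ be neither special nor a fibre. Let $\widetilde Z\subset\HH^2$ be a
component of its preimage, and $\Pi_Z$ the stabilizer of $\widetilde Z$ in
$\Gamma^2$. Call $\ell\nmid N$ \emph{bad} for $Z$ if one of the two projections of
$\Pi_Z$ fixes a point of $\mathbb P^1(\mathbb F_\ell)$, and \emph{good}
otherwise. The $i$th projection has index at most $e_i(Z)$ in $\Gamma$. By strong
approximation there are at most $\log_2(e_1e_2)$ bad primes.

The two families of elliptic curves over $Z$ are not isogenous over any finite
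cover. By \cite[\S4.4]{Deligne} and Goursat's lemma, $\Pi_Z$ is Zariski dense in
$SL_2\times SL_2$. The stabilizer $\Pi^*$ of $\widetilde Z$ in $PSL_2(\R)^2$ is
closed, and its Lie algebra is therefore an ideal. This ideal is zero, because
$Z$ is not a fibre. So $\Pi^*$ is discrete. As $\Pi_Z\backslash\widetilde Z$ has
finite area, the image of $\Pi_Z$ has finite index in $\Pi^*$. Hence
$\Pi^*\cap PGL_2(\Q)^2$ has a fixed point $o_i$ on the $\ell$-adic tree of each
factor.

The $(\ell+1)^2$ branches of $T_\ell\times T_\ell$ carry $Z$ to curves indexed by
the pairs $(v_1,v_2)$ of neighbours of the standard vertex. The group of such a
curve, conjugated back into $\Pi^*$, fixes $v_i$. If $\ell$ is good for that
curve, then $v_i$ is its only fixed point, so $v_i=o_i$. Thus \emph{at most one
branch leads to a curve for which $\ell$ is good}. If there is one, then $\Pi_Z$
fixes the neighbour $o_i$, so \emph{$\ell$ is bad for $Z$}.

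Now let $Z$ run over the curves in the statement, and $Z'$ over the components of
$\Xi$. A curve $W$ with $\pi_1W=Z$ and $\pi_2W=Z'$ satisfies
$\deg(W/Z)e_i(Z)=\deg(W/Z')e_i(Z')$. Here $Z'$ is not special, and
$e_i(Z')\le I^2$ by \eqref{fibre}. Applying the last paragraph to $Z'$, we get
$$\sum_{Z:\ \ell\text{ good}}e_2(Z)\operatorname{mult}_Z\Xi_\ell\le
\sum_{\substack{Z':\ \ell\text{ bad}\\ e_1(Z'),\,e_2(Z')\le I^2}}
e_2(Z')\operatorname{mult}_{Z'}\Xi .$$
Sum over $\ell$. Each $Z$ has $\gg R/\log p$ good primes in the range, and each
$Z'$ has $O(\log p)$ bad ones. By \eqref{dominate},
$$\frac R{\log p}\sum_Z\alpha_Ze_2(Z)\ll\frac mR\,sI\log p,$$
which is the assertion.
\end{proof}

\begin{Lemma}\label{nef}
Let $m_1=\lfloor(p/|H|)^{1/4}\rfloor$. Then $\cA-m_1\Delta$ is nef.
\end{Lemma}

\begin{proof}
Suppose that an irreducible curve $Z$, with $e=e_1+e_2$, satisfies
\begin{equation}\label{many}
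Z\cdot\Delta>Ie/m_1\ge tp^{3/4}e .
\end{equation}
Then $Z$ is neither a fibre nor $\Delta$, and adjunction gives $Z^2\ge-Ie/6$.
Take $m=2m_1$ in Lemma \ref{negative}. Then
$\alpha_ZZ^2\le(\cA-m\Delta)\cdot Z<-Ie$, so $\alpha_Z\ge1$. The bound in that
lemma is $o(1)$, so $Z$ is special. Also $e_i\le I$ by \eqref{fibre}. The Hodge
index theorem gives
$$(Z\cdot\Delta-e)^2\le2g(2e_1e_2-Z^2)\ll I^2e,$$
so $e\ll m_1^2\le p^{1/2}$. The graph of a nontrivial diamond operator meets
$\Delta$ only at cusps, of which there are at most $4t$. So $Z$ is not such a graph.

Write $Z$ as the image of $\{(\tau,\gamma\tau)\}$, where $\gamma$ is a primitive
integer matrix of determinant $\nu$. Then
$e_1=(\Gamma:\Gamma\cap\gamma^{-1}\Gamma\gamma)$. Every edge of the tree at $p$
other than the standard one has a $\Gamma$-orbit of length at least $p$. So
$\gamma$ fixes or reverses the standard edge. It follows that the image $Z_0$ of
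$Z$ in $X_0(N)^2$ has degree $e_0\le e_1$ over each factor, and that $\nu=\nu'$ or
$\nu=p\nu'$ with $\nu'\le23e_0$.

We count the intersections of $Z_0$ with the diagonal $\Delta_0$. The four cusps
contribute at most $4e_0$. Elsewhere each branch meets $\Delta_0$ transversally,
at a curve with a non-scalar endomorphism $\phi$ of degree $\nu$.
\begin{itemize}
\item If $\nu=\nu'$, there are $O(\sigma(\nu))$ pairs consisting of a curve and
such a $\phi$, by the Kronecker--Hurwitz relation. As $4\nu<p^2$, the map $\phi$
is not scalar modulo $p$, so it stabilizes at most two subgroups of order $p$.
\item If $\nu=p\nu'$, then $\phi$ determines the subgroup of order $p$. Its trace
is divisible by $p$, hence is $0$. The number of pairs is bounded by a constant
times the Hurwitz class number of $4\nu$, which is $O(\nu^{1/2}\log^2\nu)$.
\end{itemize}
So $Z_0\cdot\Delta_0\ll e_0p^{1/2}\log^2p$. By the projection formula,
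$$Z\cdot\Delta\le(te_1/e_0)\,Z_0\cdot\Delta_0\ll tp^{1/2}e\log^2p,$$
contradicting \eqref{many}.
\end{proof}

\subsection{The auxiliary form}
Let $\cN$ be the negative part of $\cA-m\Delta$, and let $\cN_y$ be the restriction
of $\lfloor\cN\rfloor$ to $X\times\{y\}$.

\begin{Lemma}\label{section}
There are $y\in D$, an effective divisor $Z_1$ on $X$ with
$$\deg Z_1\ll m^3|H|p^{-1}\log p,$$
and a form $F$ of weight $36$ on $\Gamma^2$, of size at most $3h$, with the following
properties. The form $F(\cdot,y)$ is nonzero, and its divisor $Z$ contains $my$.
At every point of $D$, the multiplicity of $Z$ is at most that of $my+\cN_y+Z_1$.
\end{Lemma}

\begin{proof}
\emph{Small forms span a subspace of small codimension.} Let $\zeta=e^{2\pi i/N}$.
The Eisenstein series of weight $1$ attached to the $N$-division points are
permuted by $SL(2,\Z)$ and by Galois. In the usual normalization, and after
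multiplication by $2N$, the $n$th coefficient of each lies in $\Z[\zeta]$ and has
absolute value $(p(n+1))^{O(1)}$. By Theorem B, $H^0(\cL^3)$ has a basis
$(f_\alpha)$ consisting of traces to $\Gamma$ of monomials in these series. Each
$f_\alpha(\tau)f_\beta(\tau')$ has size $O(\log p)$.

A form $F=\sum c_{\alpha\beta}f_\alpha(\tau)f_\beta(\tau')$ lies in
$V=H^0(3\cA-m\Delta)$ if and only if $\partial_{\tau'}^iF|_{\tau'=\tau}=0$ for
$i<m$. When the earlier derivatives vanish, the $i$th is a modular form of weight
$72+2i$. It is then enough to test $O(mI)$ of its Fourier coefficients. So $V$ is
cut out by $r_0\ll m^2I$ independent linear equations over $\Z[\zeta]$, whose
coefficients have all conjugates bounded by $p^{O(m)}$.

Call $F\in V$ \emph{small} if each $c_{\alpha\beta}$ is a polynomial in $\zeta$, of
degree less than $\varphi(N)$, with integer coefficients bounded by $e^h$. Let $V_0$
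be the span of the small forms, and let $r$ be its codimension in $V$. If $r>0$,
choose a coordinate subspace of dimension $r_0+r$ that meets $V_0$ trivially. By
Siegel's lemma it contains a nonzero element of $V$ whose integer coefficients are
bounded by $p^{O(mr_0/r)}$. This element is not small. Therefore
$$r\ll m^3I(\log p)/h .$$

\emph{Restriction to fibres.} Let $D^*$ be the sum of the $t$ translates of $D$. It
is reduced, of degree $t\delta\le I$. The class $2\cA-\mathcal K-X\times D^*$ is ample,
and $\cA-m\Delta-\cN$ is nef. By Theorem C,
$$H^1(3\cA-m\Delta-\lfloor\cN\rfloor-X\times D^*)=0 .$$
So $V'=H^0(3\cA-m\Delta-\lfloor\cN\rfloor)\subset V$ maps onto
$$\bigoplus_{y\in D^*}H^0\bigl(X,\cL^3(-my-\cN_y)\bigr).$$
The image of $V_0\cap V'$ has codimension at most $r$. So for some $y$, its
projection to the $y$th summand has codimension $r_y\le r/(t\delta)$. By Lemma
\ref{large} and \eqref{sizes}, $r_y\ll m^3|H|p^{-1}\log p$. This is less than $I$, by
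\eqref{range}.

By \eqref{fibre}, the line bundle in that summand has degree at least $2I$. So any
effective divisor of degree at most $I$ imposes independent conditions on its
sections. The base divisor $Z_1$ of the projection therefore has degree at most
$r_y$. For each point of $D$, some small form has the required multiplicity there.
A combination of at most $\delta$ of these, with integer coefficients in
$[0,\delta]$, works at all the points together. We apply this to the translate of
$D$ that contains $y$. Finally, a diamond operator moves that translate to $D$, and
it preserves both sizes and $\cN$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Proposition \ref{lower}]
The first assertion is Corollary \ref{self}.

Apply Lemma \ref{section} with $m=m_1$. Here $\cN=0$ by Lemma \ref{nef}, and $Z_1=0$
because its degree is $o(1)$. So $Z$ contains no point $x\ne y$ of $D$. Since $Z$ has
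class $0$, Lemmas \ref{mumford} and \ref{divisor} give
$-m_1\pr{x,y}=\pr{x,Z-m_1y}\le O(h)$. By Galois invariance,
\begin{equation}\label{pair}
\pr{x,x'}\ge-O(h/m_1)\quad\text{for all distinct }x,x'\in D .
\end{equation}

Now apply Lemma \ref{section} with $m=\lceil\delta\log p\rceil$, which satisfies
\eqref{range}. Put $D'=D-D_y$, and write
$$Z=my+\sum_{x\in D'}\mu_xx+Z',$$
with $Z'$ effective and disjoint from $D'$. By \eqref{fibre}, a special component of
$\lfloor\cN\rfloor$ has $\nu\le I^2$. So it does not pass through $(x,y)$ for
$x\in D'$. By Lemmas \ref{negative} and \ref{section},
\begin{equation}\label{mu}
\mu:=\sum_{x\in D'}\mu_x\ll m^3\log^2p\Bigl(\frac1{\sqrt I}+\frac{|H|}p\Bigr)
\le p^{o(1)}\,m\,\frac{d^2}{p|H|}.
\end{equation}

We pair $Z$ with $D'$. Recall that $\pr{D,x}=\|D\|^2/\delta$ for $x\in D$, and that
$|D_y|\le p^{o(1)}$. By \eqref{pair} there is a quantity
$\vartheta=\|D\|^2/\delta+p^{o(1)}h/m_1$ such that
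$$\pr{D',y}\le\vartheta-\hh,\qquad\pr{D',x}\le\vartheta\quad(x\in D').$$
By Lemmas \ref{mumford} and \ref{divisor}, $\pr{D',Z'}\le O(\delta h)$. Since
$\pr{D',Z}=0$, we obtain
$$m\hh\le(m+\mu)\vartheta+O(\delta h).$$
The last term is $o(m\hh)$. Dividing by $m$ and using \eqref{mu} proves the
proposition, and with it Theorem \ref{main}.
\end{proof}

\end{document}
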